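\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{{\rm i}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\ow}{\overline w}
\newcommand{\uw}{\underline w}

\begin{document}

\title[1d nonlinear Aubry--Andr\'e model]{1d Nonlinear Aubry--Andr\'e Model: Most Small Wave Packets Stay Localized for All Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a KAM theorem for full dimensional tori in which the only parameters are the initial data. We apply it to the cubic Schr\"odinger equation on $\Z$ with the potential $2\lambda\cos2\pi(\theta+j\alpha)$. For every $\lambda>1$ and almost every $(\alpha,\theta)$, most small initial data in an exponentially weighted ball generate solutions which are almost periodic and exponentially localized for all time. This covers the whole localized phase of the linear model. The proof uses two new facts about the almost Mathieu operator: its eigenvalues are rationally independent in a quantitative sense, and the twist matrix built from its eigenfunctions is nondegenerate.
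\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Statement of the Results.}
We study the nonlinear Aubry--Andr\'e equation
\begin{equation}\label{maineq}
\ii\dot u_j=(H_\theta u)_j\pm|u_j|^2u_j,\qquad j\in\Z,
\end{equation}
with either sign, where $H_\theta$ is the almost Mathieu operator
$$(H_\theta u)_j=u_{j+1}+u_{j-1}+2\lambda\cos2\pi(\theta+j\alpha)\,u_j,\qquad\theta\in\T=\R/\Z .$$
The equation is globally well posed in $\ell^2(\Z)$. For typical $(\alpha,\theta)$ the linear equation is localized exactly when $\lambda>1$ \cite{AA,J}. The question is whether typical wave packets stay localized in the presence of the nonlinearity.

Let $\mathcal K(m,R)$ be the set of $k\in\Z^\Z$ supported in $[-R,R]$ with $0<|k|:=\sum|k_x|\le m$. Let $\mathcal F$ be the set of $\alpha$ with the following properties.
\begin{itemize}
\item[(F1)] $\|n\alpha\|\ge cn^{-2}$ for some $c>0$ and all $n\neq0$.
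\item[(F2)] The partial quotients of $\alpha$ are unbounded.
\item[(F3)] For each $m$ there is $C$ with $|\sum_xk_xe^{2\pi\ii x\alpha}|\ge R^{-C}$ for all $R\ge2$ and $k\in\mathcal K(m,R)$.
\end{itemize}
This set has full measure (Lemma \ref{app2}). We measure sets of initial data by the uniform probability $\PP$ on a weighted ball, that is,
\begin{equation}\label{data}
u_j(0)=\varepsilon e^{-\kappa|j|}\xi_j,\qquad \xi_j\ \text{independent and uniform in the unit disc of }\C .
\end{equation}

\begin{Theorem}\label{main}
Let $\lambda>1$ and $\alpha\in\mathcal F$. There is $\kappa_0>0$ such that for almost every $\theta$ and every $0<\kappa\le\kappa_0$ there are $\varepsilon_0,C>0$ with the following property. If $0<\varepsilon<\varepsilon_0$, then with probability at least $1-\varepsilon^{c_0}$, $c_0=10^{-5}$, the solution of \eqref{maineq}, \eqref{data} is an almost periodic function of $t$ with values in $\ell^2(\Z)$, and
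\begin{equation}\label{loc}
\sup_{t\in\R}|u_j(t)|\le C\varepsilon(1+|j|)^2e^{-\kappa|j|},\qquad j\in\Z .
\end{equation}
Its orbit is dense in a full dimensional invariant torus, on which the flow is conjugate to a linear one.
\end{Theorem}

The potential is fixed before $\varepsilon$ is chosen, and it is never modified. From \eqref{loc} and the conservation of the $\ell^2$ norm we get

\begin{Corollary}
For these solutions $\sup_t\sum_je^{\kappa|j|}|u_j(t)|^2<\infty$ and $\inf_t\sup_j|u_j(t)|>0$. In particular all moments of the wave packet are bounded in time.
\end{Corollary}

One step of the proof has independent interest. Let $\cN$ be the integrated density of states of $H_\theta$. If $2t\notin\alpha\Z+\Z$, let $\cE(t)$ be the unique solution $E$ of $\cN(E)=1-2\|t\|$. For almost every $\theta$ the eigenvalues of $H_\theta$ are the numbers $E_x=\cE(\theta+x\alpha)$, $x\in\Z$, and the real normalized eigenfunction $\psi_x$ is localized near $x$ (Lemma \ref{label}).

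\begin{Theorem}\label{indep}
Let $\lambda>1$ and $\alpha\in\mathcal F$. For almost every $\theta$ and every $m$ there is $C$ such that
$$\Big|\sum_xk_xE_x\Big|\ge\exp\big(-C(\ln R)^C\big),\qquad k\in\mathcal K(m,R),\quad R\ge3 .$$
In particular the eigenvalues of $H_\theta$ are linearly independent over $\mathbb Q$.
\end{Theorem}

\begin{remark}
Theorem \ref{main} concerns most small data. It makes no claim about a prescribed datum or about large data. The exponent $c_0$ is far from optimal.
\end{remark}

\subsection{Related results.}
Whether localization survives a weak nonlinearity is a question going back to Fr\"ohlich, Spencer and Wayne \cite{FSW}; see the survey \cite{FKS}. For the Aubry--Andr\'e model, subdiffusive spreading has been seen in simulations \cite{LDM} and with cold atoms \cite{Lu}. On the other hand, Johansson, Kopidakis and Aubry \cite{JKA} argued that small wave packets should lie on infinite dimensional KAM tori, with probability tending to one, when the linear eigenstates are exponentially localized. Their numerical evidence concerns random potentials. Theorem \ref{main} confirms this picture for \eqref{maineq}.

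The closest earlier result is that of Geng, You and Zhao \cite{GYZ}. They constructed time quasi-periodic localized solutions on $\Z$ for analytic quasi-periodic potentials at large coupling. Shi and Wang \cite{SW} obtained such solutions on $\Z^d$, again at large coupling. For random potentials they were found by Bourgain and Wang \cite{BW}, and at arbitrary disorder on $\Z$ by Liu and Wang \cite{LW}. All these solutions lie on finite dimensional tori, so they do not describe typical data. For larger classes of data, localization in quasi-periodic media is known over long but finite times; see Cong, Shi and Wang \cite{CSW} and, for Maryland potentials, Cui and Zhao \cite{CZ}. Theorem \ref{main} holds for all time, for most data and for every $\lambda>1$.

Full dimensional tori were constructed in \cite{FSW,P,B,BMP}. There each mode has its own external parameter, which is used to avoid the resonances. Bernier, Gr\'ebert and Robert \cite{BGR} found infinite dimensional tori without external parameters for NLS on the circle, as limits of finite dimensional ones.

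\subsection{The main idea for proving Theorem \ref{main}.}
Our starting point is the treatment of resonances by Wang and Liang \cite{WL}, for the harmonic oscillator with a logarithmically decaying perturbation. They split the modes at a threshold which depends on the order of the resonance. Beyond the threshold the frequency shifts are so small that nonresonance is inherited from a simpler divisor. The remaining resonances are removed one by one. There are stretched exponentially many of them, so the divisors are allowed to be stretched exponentially small, and analyticity pays for this with a small power of the error at each step.

We use the same dichotomy. Let $e^{-L}$ be the error at some step. The relevant divisors $k\cdot\Omega$ have $\sum|k_x|(1+|x|)\preceq L^{3/2}$. There are $\exp(O(L^{3/4}))$ of them, and we ask for $|k\cdot\Omega|\ge e^{-L/100}$. Call a mode \emph{high} if its amplitude is below $e^{-c_0L}$.

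Suppose that $k$ involves only high modes. Then $k\cdot\Omega$ is very close to $k\cdot E$. We let the loss of analyticity depend on the mode, in such a way that only $k$ of bounded length occur in this case. Theorem \ref{indep} then applies.

Suppose that $k$ involves a low mode. Then we move $k\cdot\Omega$ by changing an amplitude, as in \cite{KP}. To first order this is governed by the twist matrix
\begin{equation}\label{T}
T_{xy}=(2-\delta_{xy})\sum_j\psi_x(j)^2\psi_y(j)^2 .
\end{equation}
This matrix is not diagonally dominant, and we do not know that it has a bounded inverse. The following substitute suffices.

\begin{lemma}\label{twist}
Let $\lambda>1$ and $\alpha\in\mathcal F$. For almost every $\theta$ and every $\beta>0$ there is $C$ such that all finitely supported real sequences $k$ satisfy
\begin{equation}\label{tw}
\sup_xe^{-\beta|x|}|k_x|\le C\sup_ye^{\beta|y|}|(Tk)_y| .
\end{equation}
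\end{lemma}

In both Theorem \ref{indep} and Lemma \ref{twist} the nondegeneracy is read off as $\Im\theta\to\infty$, as in Herman's subharmonicity argument \cite{H}. This is why $\lambda$ need not be large.

\medskip
\noindent{\it Plan of the proof.} Sect.~\ref{S2} states the KAM theorem. Sect.~\ref{S3} proves Theorem \ref{indep} and Lemma \ref{twist}, and Sect.~\ref{S4} deduces Theorem \ref{main}. The iteration is carried out in Sect.~\ref{S5} and the measure estimates in Sect.~\ref{S6}. Three elementary lemmas are in the Appendix.

\medskip
\noindent{\it Notations.} For $t\in\R$, $\|t\|={\rm dist}(t,\Z)$, and $\la x\ra=1+|x|$. Meas is Lebesgue measure. The positive constants $c,C$ may change from line to line, and $a\preceq b$ means $a\le Cb$. They never depend on $\varepsilon$, on the KAM step, or on the large scales $R$ and $L$.

\section{KAM Theorem}\label{S2}
Consider $\ii\dot z_x=\partial H/\partial\bar z_x$, $x\in\Z$, with a real Hamiltonian
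$$H=N_E+P,\qquad N_E=\sum_xE_x|z_x|^2,\qquad P=\sum P_{x_1x_2x_3x_4}z_{x_1}z_{x_2}\bar z_{x_3}\bar z_{x_4}.$$
Let $[P]$ be the average of $P$ over the arguments of all the $z_x$. Define the symmetric matrix $T$ by $[P]=\frac12\sum T_{xy}|z_x|^2|z_y|^2$. Fix $0<\mu\le1$.

\smallskip
\noindent{\bf Assumption $\mathcal A$} (Frequencies). The sequence $(E_x)$ is bounded and satisfies the estimate of Theorem \ref{indep} for every $m$.

\smallskip
\noindent{\bf Assumption $\mathcal B$} (Perturbation).\\
{\bf(B1)} $|P_{x_1x_2x_3x_4}|\preceq\min_i\la x_i\ra\,\exp(-\mu\max_{i,l}|x_i-x_l|)$.\\
{\bf(B2)} The matrix $T$ satisfies \eqref{tw} for every $\beta>0$.

\smallskip
\noindent{\bf Assumption $\mathcal C$} (Data). We have $z_x(0)=\zeta_x=\varepsilon\sum_j\psi_x(j)e^{-\kappa|j|}\xi_j$, where $\xi$ is as in \eqref{data} and $(\psi_x)$ is a real orthonormal basis of $\ell^2(\Z)$ with $|\psi_x(j)|\preceq\la x\ra e^{-\mu|x-j|}$.

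\smallskip
We set
$$w_x=\kappa|x|+\ln(1/\varepsilon).$$
For $\kappa\le\mu/10$ the assumptions give
\begin{equation}\label{basic}
|\zeta_x|\preceq\la x\ra e^{-w_x},\qquad|T_{xy}|\preceq\min(\la x\ra,\la y\ra)e^{-\mu|x-y|}.
\end{equation}

\begin{Theorem}[KAM]\label{KAM}
Suppose that Assumptions $\mathcal A$, $\mathcal B$, $\mathcal C$ hold and $0<\kappa\le\mu/10$. If $\varepsilon$ is small, then with probability at least $1-\varepsilon^{c_0}$ there exist\\
(i) a sequence $\zeta^*$ with $\zeta^*_x\neq0$ and $|\zeta_x^*-\zeta_x|\le e^{-5w_x/2}$ for all $x$;\\
(ii) rationally independent frequencies $\Omega_x^*$ with $|\Omega^*_x-E_x|\preceq e^{-3w_x/2}$;\\
(iii) a continuous embedding $\Phi$ of the torus $\{|z_x|=|\zeta_x^*|,\ x\in\Z\}$ into $\ell^2$, with $|\Phi(z)_x-z_x|\le e^{-5w_x/2}$;\\
such that $z(t)=\Phi(e^{-\ii\Omega^*t}\zeta^*)$, $t\in\R$, solves the equation with $z(0)=\zeta$.
\end{Theorem}

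\section{Estimates on eigenvalues and eigenfunctions}\label{S3}
Throughout this section $\lambda>1$ and $\alpha\in\mathcal F$. Let $\Sigma$ be the spectrum of $H_\theta$, which does not depend on $\theta$. We use the following known results.
\begin{itemize}
\item[(K1)] For almost every $\theta$, $H_\theta$ has a basis of exponentially decaying eigenfunctions \cite{J}. Its eigenvalues are simple. Moreover $\int\sup_t|e^{-\ii tH_\theta}(0,n)|\,d\theta\le Ce^{-c|n|}$ \cite{JK}.
\item[(K2)] The function $g(E)=\int\ln|E-s|\,d\cN(s)-\ln\lambda$ vanishes on $\Sigma$, by \cite{BJ} and the Thouless formula. The function $\cN$, and hence $g$, is H\"older continuous \cite{AJ}. Thus $\Sigma$ is a regular compact set with capacity $\lambda$ and Green function $g$.
\item[(K3)] On each bounded gap of $\Sigma$ one has $\cN\equiv n\alpha$ mod $1$ for some $n\ne0$. This gap $G_n$ has length at most $Ce^{-c|n|}$ \cite{LYZZ}. By (K2), $\max_{G_n}g\le Ce^{-c|n|}$.
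\item[(K4)] The dual operator $v_n\mapsto\lambda(v_{n+1}+v_{n-1})+2\cos2\pi(\phi+n\alpha)v_n$ also has integrated density of states $\cN$ \cite{AS}.
\item[(K5)] If $S\subset\R$ is a regular compact set and the maxima of its Green function over the bounded gaps have a finite sum $p$, then its monic Chebyshev polynomials satisfy $\max_S|\mathcal C_l|\le2e^{p}\,{\rm cap}(S)^l$ \cite{CSZ}.
\end{itemize}

\subsection{Labelling the eigenfunctions.}
The labelling below comes from Aubry duality and is known; compare \cite{JKa}. We give a proof because we need the moment bound.

\begin{lemma}\label{label}
There are $0<\mu\le1$ and $A\in L^4(\T)$, $A\ge1$, such that for almost every $\theta$ the eigenvalues of $H_\theta$ are the distinct numbers $E_x=\cE(\theta+x\alpha)$, $x\in\Z$, and
$$\psi_x(j;\theta)=\pm\psi_0(j-x;\theta+x\alpha),\qquad|\psi_x(j)|\le A(\theta+x\alpha)e^{-2\mu|x-j|}.$$
\end{lemma}

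\begin{proof}
Let $2\theta\notin\alpha\Z+\Z$, let $H_\theta u=Eu$ with $u$ exponentially decaying, and put $\hat u(\phi)=\sum u_je^{2\pi\ii j\phi}$. Then $v_n=e^{2\pi\ii n\theta}\hat u(\phi+n\alpha)$ solves the dual equation at energy $E$. The Wronskian $\Im(v_1\bar v_0)$ is invariant under $\phi\mapsto\phi+\alpha$, hence constant. If it vanished, $\hat u/\overline{\hat u}$ would be an eigenfunction of this rotation with eigenvalue $e^{-4\pi\ii\theta}$, which is excluded. So $\hat u$ has no real zero. Let $x$ be its winding number, which we call the label of $u$.

The argument of $v_{n+1}/v_n$ stays in $(0,\pi)$ or stays in $(-\pi,0)$, and its mean is $2\pi(\theta+x\alpha)$ mod $2\pi$. Thus the sign changes of $\Re v_n$ have density $2\|\theta+x\alpha\|$. Sturm oscillation theory and (K4) give $E=\cE(\theta+x\alpha)$. In particular each label occurs at most once.

Put $\psi_x=0$ if the label $x$ does not occur. The covariance formula is clear. It gives $\int\|\psi_0\|^2d\theta=\int\sum_x\psi_x(0)^2d\theta=1$, so almost surely all labels occur.

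The time average of $|e^{-\ii tH_\theta}(0,n)|^2$ is $\sum_x\psi_x(0)^2\psi_x(n)^2$. By (K1) and covariance, for small $b>0$ the function
$$\Gamma(\theta)=\sum_{j,n}\psi_0(j)^2\psi_0(n)^2e^{4b|j-n|}\ge1$$
is integrable. Choose $n$ with $\sum_j\psi_0(j)^2e^{4b|j-n|}\le\Gamma$. The function $F(z)=\sum\psi_0(j)z^{j-n}$ is bounded by $C\Gamma^{1/2}$ for $|\ln|z||\le b$, and $\max_{|z|=1}|F|\ge1$. By Lemma \ref{app1} the mean of $\ln|F|$ on the unit circle is at least $-C\ln(2\Gamma)$.

The mean of $\ln|F|$ on $|z|=e^s$ is convex in $s$, and its slope at $s=0$ is the winding number $-n$. Therefore $|n|\preceq\ln(2\Gamma)$, and $|\psi_0(j)|\le C\Gamma^Ce^{-2b|j|}$. Since also $|\psi_0(j)|\le1$, we may raise this bound to a small power. We get $|\psi_0(j)|\le C\Gamma^{1/4}e^{-2\mu|j|}$.
\end{proof}

By the Borel--Cantelli lemma, for almost every $\theta$
\begin{equation}\label{sule}
|\psi_x(j)|\preceq\la x\ra^{1/4}e^{-2\mu|x-j|}.
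\end{equation}

\subsection{Proof of Theorem \ref{indep}.}
{\it Step 1. Analytic continuation of $\cE$.} For $\Im E<0$ let
$$\Theta(E)=\frac{\ii}{2\pi}\Big(\int\ln(E-s)\,d\cN(s)-\ln\lambda\Big).$$
On the real axis $\Theta=\frac12(1-\cN)+\frac{\ii}{2\pi}g$. This is the comb map of the regular set $\Sigma$; see \cite{EY}. It maps the lower half-plane conformally onto the half-strip $\{0<\Re z<\frac12,\ \Im z>0\}$, with one vertical slit removed for each gap.

We extend the inverse map by $\cE(z+1)=\cE(z)$ and $\cE(-\bar z)=\cE(\bar z)=\overline{\cE(z)}$. The resulting function has the following properties.
\begin{itemize}
\item[(a)] It is bounded on horizontal strips, and $e^{2\pi\ii z}\cE(z)\to\lambda$ as $\Im z\to+\infty$.
\item[(b)] It is holomorphic off $\R$ and off vertical slits centered at the real points $t$ with $2t\equiv n\alpha$, $n\ne0$. By (K3) their heights are at most $Ce^{-c|n|}$. At almost every real $t$ both vertical limits equal $\cE(t)$.
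\item[(c)] Its boundary values on a slit are real. Hence $\cE(t\pm0+\ii y)=\cE(-t\mp0+\ii y)$ below the tip.
\end{itemize}
Put $E_x(z)=\cE(z+x\alpha)$. All slits of these functions lie on the lines $\Re z=t$ with $2t+l\alpha\in\Z$, $l\in\Z$. For such $t$ we have $t+(l-x)\alpha\equiv-(t+x\alpha)$. So by (c), \emph{crossing this line either leaves $E_x$ continuous or exchanges $E_x$ and $E_{l-x}$}. The exchange takes place only at heights below $Ce^{-c|l-2x|}$.

\smallskip
{\it Step 2. A symmetric product.} Fix $m$, a large $R$, $k\in\mathcal K(m,R)$ and $\theta_0\in\T$. Constants may depend on $m$, but not on $k$ or $\theta_0$. Let $r=(\ln R)^{-6}$. Choose once and for all $\phi_*$ with $\|\phi_*+n\alpha\|\ge\frac1{20}\la n\ra^{-2}$ for all $n\in\Z$; these inequalities exclude a set of measure less than $1$.

By (F1), any $r^{-C}$ consecutive integers contain some $b$ with $\|2\theta_0+2b\alpha-\phi_*\|\le r$. Hence ${\rm supp}\,k$ is contained in a set $W\subset[-2R,2R]$ which is a union of at most $m$ intervals of length at most $r^{-C}$, all of whose endpoints $b$ have this property. Fix $Y$ larger than the heights of all slits, and define
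$$\Pi(z)=\prod_{k'}\Big(C_1^{-1}\sum_xk'_xE_x(z)\Big).$$
Here $k'$ runs over all integer vectors supported in $W$ with $0<|k'|\le m$. The constant $C_1$ is chosen so that every factor has modulus at most $1$ for $|\Im z|\le Y+2$. There are at most $r^{-C}$ factors, and $|k\cdot E(\theta)|\ge C_1|\Pi(\theta)|$.

The product is invariant under permutations of $W$. So it can jump only where an exchange involves exactly one index in $W$. In that case an endpoint $b$ lies between $x$ and $l-x$, and $n=l-2b$ satisfies $|n|\le|l-2x|$. By Morera's theorem, $\Pi$ is holomorphic off $\R$ and off slits indexed by pairs $(b,n)$. Their heights are at most $Ce^{-c|n|}$, and their centers $t$ satisfy
\begin{equation}\label{centers}
2\|t-\theta_0\|\ge\|\phi_*+n\alpha\|-r\ge\tfrac1{20}\la n\ra^{-2}-r .
\end{equation}

\smallskip
{\it Step 3. A lower bound near $\theta_0$.} By (a), (F3) and the maximum principle in the variable $e^{2\pi\ii z}$,
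$$\max_{\Im z=Y+1}|\Pi|\ge\exp(-r^{-C}\ln R).$$
The region $\{|\Re z-\theta_0|\le c\,\Im z,\ \Im z\ge r/4\}$ meets no slit of $\Pi$. Indeed, by \eqref{centers} a slit with $|n|\le cr^{-1/2}$ is at distance at least $c\la n\ra^{-2}$ from $\theta_0$, and the other slits have height less than $r/4$.

We apply the three circles theorem along a chain of $O(\ln(1/r))$ discs, first along $\Im z=Y+1$ and then down this region. Each disc multiplies the exponent by a constant. We find $z_1$ with
$$|z_1-\theta_0|\le r,\qquad\Im z_1\ge r/4,\qquad|\Pi(z_1)|\ge e^{-B},\qquad B=r^{-C}\ln R .$$

\smallskip
{\it Step 4. Removing the small slits.} Let $M=B(\ln R)^3$. We use $(z-\theta_0)/r$ as the variable and call it $z$ again. Consider the slits $s$ of $\Pi$ with centers $t_s\in[-5,5]$. Their indices satisfy $\|\phi_*+n_s\alpha\|\le11r$. Hence $|n_s|\ge cr^{-1/2}$, and by (F1) the indices belonging to one endpoint $b$ are $cr^{-1/2}$ apart. In the new variable the heights are at most $e^{-2c|n_s|}$. With $J_s=\lfloor M/|n_s|\rfloor$ we have
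$$J:=\sum_sJ_s\preceq Mr^{1/2}\ln M .$$

In $|z|<4$ the distribution $\bar\partial\Pi$ is the sum of the jump measures on these slits. To see this, integrate by parts over $|\Im z|>y$ and let $y\to0$. The horizontal boundary terms cancel by (b), and the slits have finite total length. Thus $\Pi=\Pi_0+\sum_s\Pi_s$, where $\Pi_0$ is holomorphic in $|z|<4$ and $\Pi_s$ is the Cauchy integral over $s$ of a function bounded by $2$.

Replace each $\Pi_s$ by the first $J_s$ terms of its expansion in powers of $(z-t_s)^{-1}$. Outside the disc $|z-t_s|<e^{-c|n_s|}$ the error is
$$\preceq e^{-c|n_s|(J_s+1)}\le e^{-c\max(M,|n_s|)}.$$
We obtain a meromorphic function $F$ with $|F-\Pi|\le e^{-c_1M}$ outside a family of discs whose radii sum to at most $\exp(-c(\ln R)^3)$.

The function $G=F\prod_s((z-t_s)/10)^{J_s}$ is holomorphic in $|z|<4$, and $|G|\le|F|$. Some circle with center $0$ and radius in $(3,4)$ avoids the discs, so $|G|\le2$ in $|z|\le3$. Also $|G(z_1)|\ge\frac12\,40^{-J}e^{-B}$. Lemma \ref{app1} gives
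$${\rm Meas}\{t\in[-1,1]:|\Pi(t)|<e^{-c_1M}\}\preceq e^{-cM/(J+B)}+e^{-c(\ln R)^3}\preceq e^{-(\ln R)^2}.$$

Finally we sum over $O(1/r)$ points $\theta_0$, over the $O(R^m)$ vectors $k$, and over the integers $R$. The sum converges. Since $M\le(\ln R)^C$, the Borel--Cantelli lemma proves the theorem. \qed

\subsection{A lower bound for Gram determinants.}
Let $T=T(\theta)$ be the matrix \eqref{T}. The Schur test gives $\|T\|\le2$. By Lemma \ref{label}, $T_{x+1,y+1}(\theta)=T_{xy}(\theta+\alpha)$. A subscript $[1,r]$ denotes the restriction of a matrix to this interval.

\begin{lemma}\label{gram}
There is $C$ such that $\int\ln\det(T^2)_{[1,r]}\,d\theta\ge-Cr$ for all $r\ge1$.
\end{lemma}

\begin{proof}
Let $L$ run through the denominators $q_n$ of the convergents of $\alpha$ with $q_{n+1}\ge100q_n$. By (F2) there are infinitely many. Let $e_a,\varphi_a$ be the eigenvalues and normalized eigenvectors of $H^L=(H_\theta)_{[1,L]}$. Let $T^L$ be defined by \eqref{T} with the $\varphi_a$ in place of the $\psi_x$. We first show that
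\begin{equation}\label{finite}
\int\ln|\det T^L|\,d\theta\ge-CL .
\end{equation}

Let $p$ be the characteristic polynomial of $H^L$, and $p_j$ that of $H^L$ with the site $j$ removed. Then $\varphi_a(j)^2=p_j(e_a)/p'(e_a)$. Hence $\det T^L=Q/V^2$, where
$$V=\prod_ap'(e_a),\qquad Q=\det\Big((2-\delta_{ab})\sum_jp_j(e_a)p_j(e_b)\Big).$$
Both are symmetric in the $e_a$, so they are trigonometric polynomials in $\theta$.

As $\Im\theta\to+\infty$, $e^{2\pi\ii\theta}H^L$ tends to the diagonal matrix with the distinct entries $\lambda e^{-2\pi\ii j\alpha}$. Therefore $Q/V^2\to1$, and the extreme coefficient of $V$ has modulus
$$v=\lambda^{L(L-1)}\big|\det(e^{2\pi\ii lj\alpha})_{0\le l,j<L}\big|^2 .$$
By Jensen's formula, $\int\ln|Q|\,d\theta\ge2\ln v$.

The numbers $j\alpha$ are within $1/(100L)$ of the distinct multiples of $1/L$ modulo $1$. Expanding the exponentials, we see that $L^{-1/2}(e^{2\pi\ii lj\alpha})$ differs from a unitary matrix by at most $e^{2\pi/100}-1<\frac12$ in norm. So
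\begin{equation}\label{vlow}
v\ge\lambda^{L(L-1)}L^L4^{-L}.
\end{equation}

For real $\theta$ we have $|V|=\det(\mathcal C_l(e_a))^2$, where $\mathcal C_l$, $0\le l<L$, are the Chebyshev polynomials of $\Sigma$. By (K2), (K3), (K5) and the Bernstein--Walsh inequality, $|\mathcal C_l(E)|\preceq\lambda^le^{lg(E)}$. The $e_a$ lie in the convex hull of $\Sigma$. Each gap contains at most four of them, because $H^L$ is a direct summand of a rank four perturbation of $H_\theta$. Hence $\sum_ag(e_a)\le C$, and Hadamard's inequality gives
$$|V|\le\lambda^{L(L-1)}\prod_a\big(CLe^{2Lg(e_a)}\big)\le\lambda^{L(L-1)}L^LC^L .$$
Together with \eqref{vlow} this proves \eqref{finite}.

Next fix a typical $\theta$ and let $L\to\infty$. For $\sqrt L\le x\le L-\sqrt L$, the restriction of $\psi_x$ is an approximate eigenvector of $H^L$ with error $e^{-c\sqrt L}$, by \eqref{sule}. By Theorem \ref{indep}, the intervals of radius $\exp(-L^{1/4})$ around these $E_x$ are disjoint. Each contains some $e_a$, so all but $O(\sqrt L)$ of them contain exactly one. For those, $\|\varphi_a\mp\psi_x\|\le e^{-c\sqrt L}$.

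Thus, after reordering, $T^L-T_{[1,L]}$ is the sum of a matrix of rank $O(\sqrt L)$ and a matrix of norm $o(1)$. Both $T^L$ and $T_{[1,L]}$ have norm at most $2$. For fixed $s>0$, interlacing, dominated convergence and \eqref{finite} give
$$\int\ln\det\big((T_{[1,L]})^2+s\big)\,d\theta\ge-CL-o(L),$$
with $C$ independent of $s$. Now use $(T_{[1,L]})^2\le(T^2)_{[1,L]}$ and Fischer's inequality for blocks of length $r$. Letting $L\to\infty$ we get $\int\ln\det((T^2)_{[1,r]}+s)\,d\theta\ge-Cr$. It remains to let $s\downarrow0$.
\end{proof}

\subsection{Proof of Lemma \ref{twist}.}
It suffices to treat a fixed $\beta<\mu/2$. By Lemma \ref{label} the function $B(\theta)=2+\sum_ye^{\mu|y|}|T_{y0}|$ is integrable. So for almost every $\theta$ we have $B_x:=B(\theta+x\alpha)\preceq\la x\ra$.

Let $\phi:\Z\to\R$ have Lipschitz constant at most $\mu/2$, and let $t_x^\phi$ be the column $x$ of $e^\phi Te^{-\phi}$. Then $\|t_x^\phi\|\le B_x$. For finite $\Lambda\subset\Z$ let $\cD_\phi(\Lambda)$ be the volume spanned by the $t_x^\phi$, $x\in\Lambda$. It is submultiplicative under disjoint unions. By the Cauchy--Binet formula, $\ln\cD_\phi(\Lambda)$ is convex in $\phi$. For $\phi(x)=bx$ we write $t^b_x$ and $\cD_b$.

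\smallskip
{\it Step 1. Linear weights.} Let
$$a(b)=\lim_{r\to\infty}\frac1r\int\ln\cD_b([1,r])\,d\theta,\qquad|b|\le\mu/2 .$$
The limit exists by subadditivity. The function $a$ is convex and bounded above, and $a(0)>-\infty$ by Lemma \ref{gram}. Hence $a$ is finite everywhere.

Let $d_r(\theta)$ be the distance from $t^b_0$ to the span of $t^b_{-1},\dots,t^b_{-r}$. It decreases to a limit $d_\infty$. Writing volumes as products of successive distances, we find
$$\int\ln d_\infty\,d\theta=a(b),\qquad\cD_b(\Lambda)\ge\prod_{x\in\Lambda}d_\infty(\theta+x\alpha).$$
By Birkhoff's theorem, for almost every $\theta$,
\begin{equation}\label{lower}
\ln\cD_b(\Lambda)\ge a(b)|\Lambda|-o(L)\quad\text{for all intervals }\Lambda\subset[-2L,2L].
\end{equation}

Choose a point $b$ of differentiability of $a$ with $|b|<\beta/2$. Then choose $0<\eta<\beta/2$ so small that
$$\Delta:=a(b+\eta)+a(b-\eta)-2a(b)\le\eta/100 .$$

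\smallskip
{\it Step 2. Broken weights.} For $|x_0|\le L$ put $\Lambda=[x_0-L,x_0+L]$ and $\phi_\pm(x)=bx\pm\eta|x-x_0|$. We claim that for almost every $\theta$, uniformly in $x_0$,
\begin{equation}\label{upper}
\ln\cD_{\phi_\pm}(\Lambda')\le L(2a(b)+\Delta)+o(L),\qquad\Lambda'=\Lambda\ \text{ or }\ \Lambda\setminus\{x_0\}.
\end{equation}
Given $\epsilon>0$, choose $r$ and then $s>0$ such that
$$\frac1r\int\ln\big(\cD_{b'}([1,r])+s\big)\,d\theta\le a(b')+\epsilon,\qquad b'=b\pm\eta .$$
Consider the blocks $J=(jr,(j+1)r]\subset\Lambda$ at distance at least $\sqrt L$ from $x_0$. Let $b'$ be the slope of $\phi_\pm$ on $J$. For $x\in J$ we have $\|t_x^{\phi_\pm}-t_x^{b'}\|\le2B_xe^{-\mu\sqrt L/2}$, so $\cD_{\phi_\pm}(J)\le\cD_{b'}(J)+s$ for large $L$. The remaining $O(\sqrt L)$ columns have norm $O(L)$. Submultiplicativity and Birkhoff's theorem for the rotation by $r\alpha$ give \eqref{upper} up to $2\epsilon L$. This proves the claim.

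\smallskip
{\it Step 3. Conclusion.} By convexity, \eqref{lower} and \eqref{upper},
$$\ln\cD_{\phi_-}(\Lambda)\ge2\ln\cD_b(\Lambda)-\ln\cD_{\phi_+}(\Lambda)\ge L(2a(b)-\Delta)-o(L).$$
The distance from $t^{\phi_-}_{x_0}$ to the span of the other columns in $\Lambda$ equals $\cD_{\phi_-}(\Lambda)/\cD_{\phi_-}(\Lambda\setminus\{x_0\})$. It is therefore at least $e^{-2\Delta L-o(L)}\ge e^{-\eta L/10}$ for $L\ge L_0(\theta)$.

Let $k$ be finitely supported, and put $\mathcal M=\max_xe^{bx-\eta|x|/10}|k_x|$. Then
\begin{align*}
e^{bx_0-\eta L/10}|k_{x_0}|&\le\|e^{\phi_-}T1_\Lambda k\|_{\ell^2}\le\|e^{\phi_-}Tk\|_{\ell^2}+\sum_{x\notin\Lambda}B_xe^{\phi_-(x)}|k_x|\\
&\le\|e^{by}Tk\|_{\ell^2}+CLe^{-4\eta L/5}\mathcal M .
\end{align*}
Take $L=\max(|x_0|,L_0)$ with $L_0$ large, and maximize over $x_0$. This gives $\mathcal M\le C\|e^{by}Tk\|_{\ell^2}+\frac12\mathcal M$, which implies \eqref{tw}. \qed

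\section{Application to the Aubry--Andr\'e model}\label{S4}
\noindent{\bf Proof of Theorem \ref{main}.} Let $\mu$ be as in Lemma \ref{label} and let $\kappa_0=\mu/10$. Fix $\theta$ for which the conclusions of Sect.~\ref{S3} hold. In the coordinates $u=\sum z_x\psi_x$, equation \eqref{maineq} has the Hamiltonian $N_E+P$ with
$$P_{x_1x_2x_3x_4}=\pm\frac12\sum_j\psi_{x_1}(j)\psi_{x_2}(j)\psi_{x_3}(j)\psi_{x_4}(j).$$
The matrix of $[P]$ is \eqref{T}, up to sign. Assumption $\mathcal A$ is Theorem \ref{indep}, and (B2) is Lemma \ref{twist}. Both (B1) and Assumption $\mathcal C$ follow from \eqref{sule}. So Theorem \ref{KAM} applies.

The torus in (iii) is compact in $\ell^2$. The linear flow on it is almost periodic and, by (ii), minimal. Finally $\sup_t|z_x(t)|\preceq\varepsilon\la x\ra e^{-\kappa|x|}$, and summing against \eqref{sule} gives \eqref{loc}. \qed

\section{Proof of KAM Theorem}\label{S5}
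Norms which weigh a monomial by its sites go back to \cite{FSW,P}. The expansion in powers of $|z_x|^2-I_x$ is taken from \cite{B,BMP}. At each step we recenter this expansion at the current position of the initial point. We always assume that $\varepsilon$ is small.

\subsection{Norms and Poisson brackets.}
We must follow the dependence on one coordinate $\zeta_y$, and show that it has little influence on the sites closer to the origin. So fix $y\in\Z$ and let all objects be $C^1$ functions of a real parameter $\tau$. A prime denotes $d/d\tau$. For a scalar $f$ put, at a given $\tau$,
$$|f|_{(w)}=|f|+e^{3\max(w_y-w,0)}|f'| .$$
This norm is submultiplicative, and
\begin{equation}\label{mark}
|f|_{(\tilde w)}\le|f|_{(w)}\le e^{3(\tilde w-w)}|f|_{(\tilde w)}\qquad\text{for }w\le\tilde w .
\end{equation}
For sequences let $|z|_p=\sup_xe^{pw_x}|z_x|_{(w_x)}$. We put $\sigma=0.99$.

Our Hamiltonians are series $F=\sum F_{ab}z^a\bar z^b$ over finitely supported multi-indices with $|a|=|b|$. Constant terms are ignored. Let $\ow$ and $\uw$ be the maximum and the minimum of $w_x$ on the support of $a+b$. Call a sequence $s$ admissible if $0.9w_x\le s_x\le\sigma w_x$ for all $x$, and define
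$$\|F\|_s=\sum|F_{ab}|_{(\ow)}e^{5\ow-\frac32\uw-(a+b)\cdot s},\qquad\|F\|^+_s=\sum|F_{ab}|_{(\ow)}e^{5\ow-(a+b)\cdot s}.$$
Thus $\|F\|_s\le\|F\|_s^+$. By \eqref{mark}, the factors $|f|_{(\ow)}e^{5\ow-\frac32\uw}$ and $|f|_{(\ow)}e^{5\ow}$ do not increase when the support shrinks.

We write $X_F=-\ii\,\partial F/\partial\bar z$ and ${\rm ad}_FG=\{G,F\}=dG\cdot X_F$. Brackets land in the stronger norm.

\begin{lemma}\label{bracket}
Let $\rho>0$, and let $s$ and $s+\rho$ be admissible. For $j\ge1$,
$$\|{\rm ad}_F^jG\|^+_{s+\rho}\le j!\,\big(2\rho^{-2}\|F\|_s\big)^j\|G\|_s .$$
\end{lemma}

\begin{proof}
Take two monomials with extreme weights $\ow_i,\uw_i$, $i=1,2$. Their bracket is a sum over their common sites $x$. Its integer coefficients have total size at most the product of the two degrees. Removing $z_x\bar z_x$ costs $e^{2s_x}\le e^{2w_x}$. Since $\uw_i\le w_x\le\ow_i$,
$$5\max(\ow_1,\ow_2)+2w_x\le5\ow_1-\tfrac32\uw_1+5\ow_2-\tfrac32\uw_2 .$$
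With \eqref{mark} this gives $\|\{G,F\}\|_s^+\le\|DG\|_s\|DF\|_s$, where $D$ multiplies a monomial by its degree. Moreover $\|DG\|_{s+\rho}\le(e\rho)^{-1}\|G\|_s$. Spend $\rho/2$ once on $DF$ and $\rho/(2j)$ on each of the $j$ brackets, and use $(j/e)^j\le j!$.
\end{proof}

\subsection{Phase flow.}
\begin{lemma}\label{flow}
If $|z|_\sigma,|\tilde z|_\sigma\le\frac12$, then
$$|X_F(z)|_{5/2}\le\|F\|_s,\qquad|X_F(z)-X_F(\tilde z)|_{5/2}\preceq\|F\|_s|z-\tilde z|_\sigma .$$
If $F$ is real and $\|F\|_s$ is small, its flow is defined for $|z|_\sigma\le\frac25$ and $|t|\le1$, and
$$|X_F^t(z)-z|_{5/2}\le\|F\|_s,\qquad|X_F^t(z)-z-tX_F(z)|_{5/2}\preceq\|F\|_s^2 .$$
\end{lemma}

\begin{proof}
Take a monomial of degree $n$ and norm $1$ whose support contains $x$. By \eqref{mark}, its contribution to $|X_F(z)_x|_{(w_x)}$ is at most
$$n2^{1-n}\,e^{3(\ow-w_x)}e^{-\frac72\ow+\sigma w_x}\le e^{-\frac52w_x}.$$
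For the difference, $n2^{1-n}$ is replaced by $n^22^{2-n}|z-\tilde z|_\sigma$. The bounds on the flow follow by integrating the equation together with its $\tau$-derivative.
\end{proof}

The flow is symplectic. If $2\rho^{-2}\|F\|_s<1$, Taylor's formula in $t$ and Lemma \ref{bracket} show that $G\circ X_F^1=\sum_j{\rm ad}_F^jG/j!$.

\subsection{Expansion at a torus.}
Each monomial is uniquely of the form $(|z|^2)^lz^{[k]}$, where $l=\min(a,b)$, $k=a-b$ and $z^{[k]}=z^{k_+}\bar z^{k_-}$. The average $[G]$ is the part of $G$ with $k=0$, and we regard it as a function of the actions $|z_x|^2$. For a sequence $I$ define linear maps by
$$\pi_0^I\big((|z|^2)^lz^{[k]}\big)=I^lz^{[k]},\qquad\pi_1^I\big((|z|^2)^lz^{[k]}\big)=\sum_x\frac{\partial I^l}{\partial I_x}(|z_x|^2-I_x)z^{[k]} .$$

\begin{lemma}\label{proj}
Let $|I|_{2\sigma},|J|_{2\sigma}\le\frac14$ and $d=|J-I|_{2\sigma}$.
\begin{itemize}
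\item[(a)] $\|\pi_i^IG\|_s\preceq\|G\|_s$ and $\|(\pi_i^J-\pi_i^I)G\|_s\preceq d\|G\|_s$ for $i=0,1$.
\item[(b)] $\|\pi_0^JG\|_s\preceq\|\pi_0^IG\|_s+d\|\pi_1^IG\|_s+d^2\|G\|_s$.
\item[(c)] $|\nabla[G](I)|_{3/2}\preceq\|G\|_s$ and $|\nabla[G](I)|_{3}\preceq\|[G]\|^+_s$. Moreover $|\nabla[G](J)-\nabla[G](I)|_{3/2}\preceq d\|G\|_s$.
\item[(d)] Let $Q=(1-\pi_0^I-\pi_1^I)G$. Then $X_Q=0$ on the torus $|z|^2=I$, and $\pi_0^I\{Q,F\}=0$ for all $F$. If $\pi_0^IF=0$, then also $\pi_1^I\{Q,F\}=0$.
\end{itemize}
\end{lemma}

\begin{proof}
These operations do not enlarge supports. In the norm, replacing a factor $|z_x|^2$ by $I_x$ or $J_x$ gains a factor $\frac14$, and replacing it by $J_x-I_x$ gains a factor $d$. Since $n^24^{-n}$ is bounded, (a) follows.

For (b), note that $\pi_0^JG-\pi_0^IG-(\pi_0^J-\pi_0^I)\pi_1^IG$ is obtained by replacing $(|z|^2)^l$ with the second order Taylor remainder of $J^l$ at $I$.

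Part (c) is proved as Lemma \ref{flow}. The exponential factors are now
$$e^{3(\ow-w_x)-\frac72\ow+2\sigma w_x}\le e^{-\frac32w_x},\qquad e^{3(\ow-w_x)-5\ow+2\sigma w_x}\le e^{-3w_x}.$$

By continuity it suffices to prove (d) for polynomials. Let $\mathcal I$ be the ideal generated by the functions $|z_x|^2-I_x$. Then $\ker\pi_0^I=\mathcal I$ and $\ker\pi^I_0\cap\ker\pi^I_1=\mathcal I^2\ni Q$. The generators Poisson commute. Hence $\{\mathcal I^2,F\}\subset\mathcal I$ for all $F$, and $\{\mathcal I^2,\mathcal I\}\subset\mathcal I^2$.
\end{proof}

\subsection{The KAM step.}
Recall that $c_0=10^{-5}$, and let $m_0=10^8$. For $\nu\ge0$ set
$$L_\nu=\tfrac1{20}\big(\tfrac54\big)^\nu\ln\tfrac1\varepsilon,\qquad\delta_\nu=e^{-L_\nu},\qquad\gamma_\nu=\delta_\nu^{1/100},$$
$$\eta_{\nu,x}=L_\nu^{-1/2}w_x+\frac{L_\nu}{m_0}1_{\{w_x>c_0L_\nu\}},\qquad s_0=0.9w,\qquad s_{\nu+1}=s_\nu+2\eta_\nu .$$
The second term of $\eta_\nu$ is large, but a given mode pays it only during the steps at which it is high. Summing geometric series, we get
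$$\sum_\nu\eta_{\nu,x}\le\Big(10L_0^{-1/2}+\frac5{c_0m_0}\Big)w_x\le0.01w_x .$$
So all the $s_\nu$ are admissible. Let
$$\mathcal Z_\nu=\Big\{k\ne0:\ \sum_x|k_x|\eta_{\nu,x}\le L_\nu\Big\}.$$
Every $k\in\mathcal Z_\nu$ satisfies
\begin{equation}\label{Z}
|k|\le\sum_x|k_x|w_x\le L_\nu^{3/2},\qquad\sum_{w_x>c_0L_\nu}|k_x|\le m_0 .
\end{equation}

At step $\nu$ we have a real Hamiltonian $H_\nu=N_E+P_\nu$ and a point $\zeta^\nu$. Put
$$I^\nu_x=|\zeta_x^\nu|^2,\qquad\Omega^\nu=E+\nabla[P_\nu](I^\nu),\qquad R^i_\nu=\pi_i^{I^\nu}(P_\nu-[P_\nu]).$$
The induction hypothesis is
\begin{equation}\label{S}
\|P_\nu\|_{s_\nu}\le1,\qquad|\zeta^\nu|_\sigma\le\tfrac14,\qquad\|R^0_\nu\|_{s_\nu}\le\delta_\nu^{3/2},\qquad\|R_\nu^1\|_{s_\nu}\le\delta_\nu .
\end{equation}

\begin{lemma}[Iterative lemma]\label{step}
Assume \eqref{S}, and assume that $|k\cdot\Omega^\nu|\ge\gamma_\nu/2$ for all $k\in\mathcal Z_\nu$. Then there is a real $F_\nu$ with $\|F_\nu\|_{s_\nu}\le\delta_\nu^{0.97}$ such that
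$$H_{\nu+1}=H_\nu\circ X^1_{F_\nu},\qquad\zeta^{\nu+1}=X_{F_\nu}^{-1}(\zeta^\nu)$$
satisfy the last two inequalities of \eqref{S} at step $\nu+1$. Moreover
\begin{equation}\label{incr}
\|P_{\nu+1}-P_\nu\|_{s_{\nu+1}}+\|[P_{\nu+1}-P_\nu]\|^+_{s_{\nu+1}}\le\delta_\nu^{0.9}.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $\nu$ and write $+$ for $\nu+1$. Constants and powers of $L$ are absorbed in small powers of $\delta$. With $R=R^0+R^1$ and $Q=(1-\pi^I_0-\pi^I_1)P$ we have
$$H=N_\Omega+R+Q,\qquad\|Q\|_s\preceq1 .$$

{\it The linearized equation.} Let $R_<$ be the part of $R$ with $k=a-b\in\mathcal Z$, and let $R_>=R-R_<$. By the definition of $\mathcal Z$,
$$\|R_>\|_{s+\eta}\le e^{-L}\|R\|_s\le2\delta^2 .$$
Define $F=F^0+F^1$ by $F^i_{ab}=\ii R^i_{ab}/(k\cdot\Omega)$ for $k\in\mathcal Z$, and $F^i_{ab}=0$ otherwise. Then $\{N_\Omega,F\}=-R_<$ and $\pi_0^IF^1=0$. Lemma \ref{proj}(c) and \eqref{mark} give $|(k\cdot\Omega)^{-1}|_{(\ow)}\preceq|k|\gamma^{-2}$. Hence
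$$\|F^0\|_s\le\delta^{1.47},\qquad\|F\|_s\le\delta^{0.97}.$$

{\it The new Hamiltonian.} We have $\{H,F\}=-R_<+\{R+Q,F\}$. Therefore
$$P_+=N_{\Omega-E}+Q+\{Q,F^1\}+\{Q,F^0\}+S,$$
$$S=R_>+\{R,F\}+\sum_{j\ge2}\frac{{\rm ad}_F^{j-1}\{H,F\}}{j!}.$$
We apply Lemma \ref{bracket} with $\rho=L^{-1/2}\le\eta_x$. It gives
$$\|\{Q,F^0\}\|_{s_+}\le\delta^{1.4},\qquad\|S\|_{s_+}\le\delta^{1.9}.$$
It also gives \eqref{incr}, because $P_+-P+R_<$ is a sum of brackets and $[R_<]=0$. Let $G=P_+-[P_+]$. By Lemma \ref{proj}(a) and (d),
\begin{equation}\label{old}
\|\pi_0^IG\|_{s_+}\preceq\delta^{1.9},\qquad\|\pi_1^IG\|_{s_+}\preceq\delta^{1.4}.
\end{equation}

{\it The new torus.} By Lemma \ref{flow}, $I_x^+-I_x=-\{|z_x|^2,F\}(\zeta)$ up to an error which is $O(\|F\|_s^2)$ in the norm $|\cdot|_{2\sigma}$. The bracket with $|z_x|^2$ multiplies the $k$-component of $F$ by $\ii k_x$, and each $k$-component of $F^1$ vanishes at $\zeta$. So only $F^0$ contributes to the main term, and $|I^+-I|_{2\sigma}\le\delta^{1.4}$. Now \eqref{old} and Lemma \ref{proj}(a), (b) yield
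$$\|R^0_+\|_{s_+}\preceq\delta^{1.9}+\delta^{2.8},\qquad\|R^1_+\|_{s_+}\preceq\delta^{1.4}.$$
This suffices, since $\delta_+^{3/2}=\delta^{1.875}$ and $\delta_+=\delta^{1.25}$.
\end{proof}

We start from $P_0=P$ and
\begin{equation}\label{family}
\zeta^0_x(\tau)=\zeta_x+\tau e^{-w_y}\delta_{xy},\qquad|\tau|\le1 .
\end{equation}
For a quartic monomial the exponent in $\|\cdot\|_{s_0}$ is at most $5(\ow-\uw)-0.1\uw$. So (B1) gives $\|P\|_{s_0}\preceq\varepsilon^{0.1}=\delta_0^2$. By \eqref{basic}, $|\zeta^0|_\sigma\preceq\varepsilon^{0.01}$. Thus \eqref{S} holds for $\nu=0$.

As long as the divisor conditions hold, summing the increments shows that \eqref{S} persists, and that
\begin{equation}\label{sum}
\|[P_\nu-P]\|^+_{s_\nu}\le1,\qquad|\zeta^\nu-\zeta^0|_{5/2}\le1,\qquad|\Omega^\nu-E|_{3/2}\preceq1 .
\end{equation}
The objects constructed depend only on the point $\zeta^0$. The site $y$ enters only through the norms.

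\subsection{Estimates on the frequencies.}
We say that $\zeta$ satisfies $(M_\nu)$ if $\Omega^\nu$ is defined at $\tau=0$ and
$$|k\cdot\Omega^\nu|\ge\gamma_\nu\qquad\text{for all }k\in\mathcal Z_\nu .$$

\begin{lemma}\label{freq}
Suppose that $\zeta$ satisfies $(M_j)$ for all $j<\nu$. Then for every $y$, $\Omega^\nu$ is defined along \eqref{family} for $|\tau|\le h_\nu:=\gamma_\nu^{0.9}$, and there
$$\Big|\frac{d\Omega_x^\nu}{d\tau}-2T_{xy}e^{-w_y}\Re\zeta^0_y(\tau)\Big|\preceq e^{-3\max(w_x,w_y)}.$$
\end{lemma}

\begin{proof}
Let $j<\nu$ and suppose that $\Omega^j$ is defined for $|\tau|\le h_\nu$. By \eqref{Z} and \eqref{sum}, for $k\in\mathcal Z_j$ the number $k\cdot\Omega^j$ varies on this interval by at most
$$CL_j^{3/2}h_\nu\le CL_j^{3/2}\gamma_j^{9/8}\le\gamma_j/2 .$$
So Lemma \ref{step} applies on the whole interval, and the first claim follows by induction.

Next write
$$\Omega^\nu=E+TI^0+T(I^\nu-I^0)+\nabla[P_\nu-P](I^\nu).$$
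The last term is bounded in $|\cdot|_3$, by \eqref{sum} and Lemma \ref{proj}(c). Also $|I^\nu-I^0|_{3.49}\preceq1$ by \eqref{sum}. So \eqref{basic} and $3\kappa<\mu$ give $|T(I^\nu-I^0)|_3\preceq1$. Finally, $|f|_3\preceq1$ implies $|f_x'|\preceq e^{-3\max(w_x,w_y)}$.
\end{proof}

\subsection{Proof of Theorem \ref{KAM}.}
By Theorem \ref{meas} below, with probability at least $1-\varepsilon^{c_0}$ all conditions $(M_\nu)$ hold and
\begin{equation}\label{big}
|\Re\zeta_y|\ge2e^{-9w_y/8}\qquad\text{for all }y .
\end{equation}
Fix such a $\zeta$, and let nothing depend on $\tau$. By Lemmas \ref{flow}--\ref{step}, $\zeta^\nu\to\zeta^*$ and $\Omega^\nu\to\Omega^*$, with $|\Omega^*-\Omega^\nu|_{3/2}\preceq\delta_\nu^{0.9}$. Statement (i) follows from \eqref{sum} and \eqref{big}. Every finitely supported integer vector $k\neq0$ lies in $\mathcal Z_\nu$ for large $\nu$. Hence $|k\cdot\Omega^*|\ge\gamma_\nu-C|k|\delta_\nu^{0.9}>0$, which gives (ii).

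By Lemma \ref{flow}, the maps $\Phi_\nu=X^1_{F_0}\circ\dots\circ X^1_{F_{\nu-1}}$ converge uniformly on $|z|_\sigma\le\frac13$. The limit $\Phi$ satisfies $|\Phi(z)-z|_{5/2}\le1$, and $\Phi-{\rm id}$ has Lipschitz constant at most $\frac12$ in $|\cdot|_\sigma$. The torus of $\zeta^*$ is compact in this norm, so (iii) follows.

By Lemma \ref{proj}(d), the curve $e^{-\ii\Omega^\nu t}\zeta^\nu$ solves the equation of $H_\nu$ up to an error $O(\delta_\nu)$. By Gronwall's inequality, for fixed $t$ and large $\nu$ it is within $Ce^{C|t|}\delta_\nu$ of the exact solution starting at $\zeta^\nu$. The map $\Phi_\nu$ sends that solution to the solution of $H$ starting at $\zeta$. Letting $\nu\to\infty$ we obtain $z(t)=\Phi(e^{-\ii\Omega^*t}\zeta^*)$. \qed

\section{Measure estimates}\label{S6}
\begin{Theorem}\label{meas}
For small $\varepsilon$, the probability that \eqref{big} and all conditions $(M_\nu)$ hold is at least $1-\varepsilon^{c_0}$.
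\end{Theorem}

The proof needs two lemmas. The motion \eqref{family} corresponds to $\xi\mapsto\xi+\tau v^y$, where $v^y_j=\psi_y(j)e^{w_j-w_y}$. By Assumption $\mathcal C$, $\|v^y\|_{\ell^1}\preceq\la y\ra$.

\begin{lemma}\label{slice}
For every Borel set $\mathcal R$ and every $h>0$,
$$\PP(\mathcal R)\le\frac1h\sup_\xi{\rm Meas}\{\tau\in[0,h]:\xi+\tau v^y\in\mathcal R\}+Ch\la y\ra .$$
\end{lemma}

\begin{proof}
Comparing the coordinates one at a time, we see that the laws of $\xi$ and $\xi+\tau v^y$ differ by at most $C\tau\|v^y\|_{\ell^1}$ in total variation. Average over $\tau\in[0,h]$ and use Fubini's theorem.
\end{proof}

The next lemma chooses the amplitude which moves a given divisor. Fix
$$\beta=\min\Big(\frac\kappa8,\frac{\mu}{12(m_0+1)}\Big).$$

\begin{lemma}\label{choose}
Let $k\in\mathcal Z_\nu$, and suppose that $w_x\le c_0L_\nu$ for some $x\in{\rm supp}\,k$. Then there are a site $y$ with $w_y\le3c_0L_\nu$ and a number $\mathcal M\ge e^{-c_0L_\nu}$ such that
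$$|(Tk)_y|\ge ce^{-w_y/8}\mathcal M,\qquad\sum_x|k_x|e^{-w_x/2}\preceq\mathcal M .$$
\end{lemma}

\begin{proof}
Let $\varrho=c_0L_\nu/\kappa$ and $d=\varrho/(2m_0+2)$, so that $\mu d\ge6\beta\varrho$. The hypothesis implies that $\ln(1/\varepsilon)\le c_0L_\nu$ and that ${\rm supp}\,k$ meets $[-\varrho,\varrho]$. By \eqref{Z}, at most $m_0$ points of the support lie outside this interval. So there is an interval $(\varrho_1,\varrho_1+2d]\subset(\varrho,2\varrho]$ which contains no $|x|$ with $x\in{\rm supp}\,k$.

Write $k=k^1+k^2$, where $k^1$ is the restriction of $k$ to $|x|\le\varrho_1$. Put
$$\mathcal M=\max_xe^{-\beta|x|}|k^1_x|\ge e^{-\beta\varrho}\ge e^{-c_0L_\nu}.$$
The second inequality of the lemma follows, since $k^2$ contributes at most $m_0e^{-\kappa\varrho/2}$ to the sum.

By (B2) there is $y$ with $e^{\beta|y|}|(Tk^1)_y|\ge c\mathcal M$. If $|y|>\varrho_1+d$, then by \eqref{basic} and \eqref{Z} the left side would be $\preceq L_\nu^3e^{-4\beta\varrho}$, which is too small. Hence $|y|\le\varrho_1+d\le2\varrho$, and so $w_y\le3c_0L_\nu$. Now
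$$|(Tk^2)_y|\preceq L_\nu^3e^{-6\beta\varrho},\qquad|(Tk^1)_y|\ge ce^{-\beta|y|}\mathcal M\ge ce^{-3\beta\varrho}.$$
So $k^2$ is negligible. Since $\beta|y|\le w_y/8$, the first inequality follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{meas}.} By Lemma \ref{slice} with $h=e^{-w_y/16}$, the probability that \eqref{big} fails is
$$\preceq\sum_y\la y\ra e^{-w_y/16}\preceq\varepsilon^{1/16}.$$
For $k\in\mathcal Z_\nu$, let $\mathcal R_k^\nu$ be the set of data which satisfy \eqref{big} and $(M_j)$ for all $j<\nu$, and for which $|k\cdot\Omega^\nu|<\gamma_\nu$. We write $L=L_\nu$.

\smallskip
{\it Case 1: $w_x>c_0L$ on the whole support of $k$.} By \eqref{Z}, $k\in\mathcal K(m_0,L^{3/2}/\kappa)$. Assumption $\mathcal A$ and \eqref{sum} give
$$|k\cdot\Omega^\nu|\ge\exp\big(-C(\ln L)^C\big)-Ce^{-3c_0L/2}>\gamma_\nu .$$
So $\mathcal R^\nu_k$ is empty.

\smallskip
{\it Case 2: $w_x\le c_0L$ for some $x\in{\rm supp}\,k$.} Take $y$ and $\mathcal M$ from Lemma \ref{choose}. They do not depend on the data. Let $\zeta\in\mathcal R_k^\nu$ and $|\tau|\le h_\nu$. Since $h_\nu\le e^{-w_y/8}$, we have $|\Re\zeta_y^0(\tau)|\ge e^{-9w_y/8}$. We use Lemma \ref{freq} together with $3\max(w_x,w_y)\ge\frac12w_x+\frac52w_y$. As $e^{-w_y}\le\varepsilon$ is small, we get
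$$\Big|\frac d{d\tau}k\cdot\Omega^\nu\Big|\ge\mathcal M\big(ce^{-9w_y/4}-Ce^{-5w_y/2}\big)\ge\mathcal Me^{-3w_y}\ge e^{-10c_0L}.$$
Hence every segment $\{\xi+\tau v^y:0\le\tau\le h_\nu\}$ meets $\mathcal R_k^\nu$ in a set of $\tau$ of measure at most $2\gamma_\nu e^{10c_0L}$. By Lemma \ref{slice},
$$\PP(\mathcal R_k^\nu)\le2e^{-L/1000+10c_0L}+CLh_\nu\le e^{-L/1200}.$$

\smallskip
By \eqref{Z} and Lemma \ref{app3}, $\#\mathcal Z_\nu\le\exp(CL_\nu^{3/4})$. The total excluded probability is therefore at most
$$C\varepsilon^{1/16}+\sum_{\nu\ge0}\exp\big(CL_\nu^{3/4}-L_\nu/1200\big)\le C\varepsilon^{1/16}+e^{-L_0/2000}\le\varepsilon^{c_0}.$$
\qed

\section{Appendix}
The first lemma is a standard form of Cartan's estimate \cite[Lecture 11]{Le}. It follows from the case of a disc by a finite chain of discs.

\begin{lemma}\label{app1}
Let $U\subset\C$ be a domain, $K\subset U$ a compact set, and $S\subset U$ a compact segment or circle. There are $c,C>0$ with the following property. If $G$ is holomorphic in $U$, $|G|\le1$, and $\max_K|G|\ge e^{-B}$ with $B\ge1$, then for all $M>0$
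$${\rm Meas}\{z\in S:|G(z)|<e^{-M}\}\le Ce^{-cM/B}.$$
In particular $\int_S\ln|G|\ge-CB$.
\end{lemma}

\begin{lemma}\label{app2}
Almost every $\alpha$ belongs to $\mathcal F$.
\end{lemma}

\begin{proof}
This is classical for (F1) and (F2). Let $p(\alpha)=\sum k_xe^{2\pi\ii x\alpha}$ have at most $m$ terms. The Tur\'an--Nazarov inequality \cite{N} states that
$$\sum|k_x|\le\big(C/{\rm Meas}(S)\big)^{m-1}\sup_S|p|$$
for every $S\subset\T$ of positive measure. So for $k\in\mathcal K(m,R)$ the set where $|p|<R^{-m(m+2)}$ has measure $O(R^{-m-2})$. There are $O(R^m)$ such $k$, and (F3) follows from the Borel--Cantelli lemma.
\end{proof}

\begin{lemma}\label{app3}
For $K\ge1$, the number of $k\in\Z^\Z$ with $\sum|k_x|\la x\ra\le K$ is at most $e^{C\sqrt K}$.
\end{lemma}

\begin{proof}
For every $t>0$ this number is at most
$$e^{tK}\prod_x\frac{1+e^{-t\la x\ra}}{1-e^{-t\la x\ra}}\le e^{tK+C/t}.$$
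Take $t=K^{-1/2}$.
\end{proof}

\end{document}
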